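\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rhobar}{\overline{\rho}}

\newtheorem*{thmn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{An irreducibility theorem for global Galois deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for odd $p$, the fixed determinant form of Mazur's dimension conjecture for Galois deformation rings holds after a solvable base change, over any number field and in any dimension. After this base change the irreducible components of the global deformation space correspond bijectively to those of the product of the local spaces away from $p$. No automorphy or big image hypothesis is needed.
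\end{abstract}

\maketitle

\section{Introduction}

The modularity lifting theorems of Kisin \cite{Kis09} and Gee \cite{Gee06} rest on a connectedness statement: after a suitable base change, a local Barsotti--Tate deformation space has as few components as it possibly could. Much more is now known about local deformation spaces; see \cite{BIP} for the unrestricted ones, and \cite{BLL} for crystalline ones in dimension three. For global deformation spaces even the dimension is unknown in general. Mazur \cite{Maz} bounded it below by an Euler characteristic, and asked whether equality holds. This has been proved in many odd, residually automorphic cases by the Taylor--Wiles method (see \cite{Bo} and \cite{Al}, and \cite{GN} for conditional results). In this paper we prove a global counterpart of the connectedness theorem, which determines both the dimension and the components:

\begin{thmn}
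Let $p>2$, let $F$ be a number field, and let $S$ be a finite set of finite places containing those above $p$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $k$. Let $\rhobar:G_{F,S}\to\GL_n(k)$ be continuous, with $n\geq2$, and let $\mu:G_{F,S}\to\cO^\times$ be a continuous character lifting $\det\rhobar$. If $F$ is totally real, suppose that no Jordan--H\"older factor of $\ad^0\rhobar$ is totally even.

Then there is a finite tower $F'/F$ of cyclic extensions of degree $p$ such that the universal ring $R$ for lifts of $\rhobar|_{G_{F',S}}$ with determinant $\mu$ has the following properties.
\begin{enumerate}
\item $R$ is a complete intersection, flat over $\cO$, of the expected relative dimension
$$(n^2-1)(1+[F':\Q])-\sum_{v|\infty}\dim_kH^0(G_{F'_v},\ad^0\rhobar).$$
\item The irreducible components of $\Spec R$ are in bijection with those of the product of the local lifting spaces at the places of $F'$ above $S$ and prime to $p$.
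\item If $H^2(G_{F_v},\ad^0\rhobar)=0$ for all $v\in S$ prime to $p$ (for example, if there are no such $v$), then $R$ and $R/\varpi$ are unique factorisation domains.
\end{enumerate}
\end{thmn}

Here totally even means that every complex conjugation acts trivially. This hypothesis disappears after an imaginary quadratic base change, so every $\rhobar$ satisfies (1) and (2) over some solvable extension. When $\rhobar$ is absolutely irreducible, $R$ is a power series ring in $n^2-1$ variables over Mazur's ring, and (1) is his conjecture with fixed determinant over $F'$. We do not prove the conjecture over $F$ itself. Nor do we let the determinant vary, which would bring in Leopoldt's conjecture.

The proof does not try to kill the obstruction group. We first raise the degree of the field while keeping this group very small. One further cyclic extension then gives the quadratic term of every relation a very large rank, and the rest is commutative algebra. Several of the ingredients have precedents. Selmer groups and class groups in cyclic extensions of degree $p$ are controlled by the Chebotarev theorem in the work of Mazur--Rubin \cite{MR} and Ozaki \cite{Oz}. Auxiliary primes are used to remove obstructions by Ramakrishna \cite{Ra}, and to make cup products nondegenerate by Labute \cite{La} and Schmidt \cite{Sc}. In these last three papers the set $S$ grows, whereas we keep $S$ and change the field. The estimate for the singular locus of a system of quadrics is Birch's \cite{Bi}.

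Our interest in the components comes from modularity lifting. In case (3), a quotient of $R$ with the same dimension as $R$ must equal $R$. So once a big Hecke algebra over $F'$ is known to be a quotient of $R$, an $R=\mathbb{T}$ theorem needs only a lower bound for its dimension. We prove no such bound here. On the Galois side, the theorem shows that any two $p$-adic representations with the same determinant and with potentially good reduction away from $p$ lie in a single irreducible family over some finite extension (Corollary \ref{family}).

\section{Selmer groups}\label{selmer}

We begin by fixing notation and recalling Poitou--Tate duality in the form given in \cite[Chapters 5 and 6]{Ne}; see also \cite[Chapter VIII]{NSW}.

Let $p>2$, let $F$ be a number field, and let $\Sigma$ be a finite set of finite places containing the set $P$ of places above $p$. Write $G_\Sigma=G_{F,\Sigma}$ for the Galois group of the maximal extension unramified outside $\Sigma$ and $\infty$. We use the same letters for the sets of places above $\Sigma$ and $P$ in an extension of $F$. For each place $v$ fix a map $G_v=G_{F_v}\to G_\Sigma$. A \emph{module} is a finite $\F_p$-vector space $M$ with a continuous action of $G_\Sigma$, and $M^*=\Hom(M,\mu_p)$. Dimensions are over $\F_p$ unless we say otherwise, and cochains are continuous and inhomogeneous. Put
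$$\delta(M)=[F:\Q]\dim M-\sum_{v|\infty}\dim M^{G_v}.$$
This is positive unless $M=0$, or $F$ is totally real and $M$ is totally even. It is multiplied by $p$ in a cyclic extension of degree $p$.

A \emph{Selmer datum} $\M$ is a module $M$ with a $G_v$-submodule $M_v$ for each $v\in\Sigma$. It is \emph{relaxed} at $v$ if $M_v=M$, and \emph{strict} at $v$ if $M_v=0$. The dual datum $\M^*$ is $(M^*,(M_v^\perp))$. Let $H^i(\Sigma,\M)$, of dimension $h^i(\Sigma,\M)$, be the cohomology of the complex
$$C^i(G_\Sigma,M)\oplus\bigoplus_{v\in\Sigma}C^{i-1}(G_v,M/M_v),\qquad d(c,(c_v))=(dc,(c|_{G_v}-dc_v)).$$
If $\M$ is strict on $\Theta\subset\Sigma$ and relaxed elsewhere we write $H^i_\Theta(\Sigma,M)$, omitting $\Theta$ if it is empty. Cup product with a cochain $c'$ of $G_\Sigma$ is given by $(c,(c_v))\cup c'=(c\cup c',(c_v\cup c'))$. We use the following facts.

\begin{enumerate}
\item[(D1)] Cup product gives a perfect pairing $\langle\ ,\ \rangle$ between $H^i(\Sigma,\M)$ and $H^{3-i}(\Sigma,\M^*)$, with values in $H^3_\Sigma(\Sigma,\mu_p)=\F_p$. It is functorial in $\M$, and cup products are associative and graded commutative. The value of the pairing is unchanged by enlarging $\Sigma$, if one class is inflated and the other is represented by a cochain which vanishes on the new groups $G_v$.
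\item[(D2)] Put $\chi(\M)=\delta(M)-\sum_{v\in P}[F_v:\Q_p]\dim M/M_v$. Then $\chi(\M^*)=-\chi(\M)$, and the Euler characteristic formulas give
$$|h^1(\Sigma,\M)-h^1(\Sigma,\M^*)-\chi(\M)|\leq\dim M,\qquad h^1(\Sigma,M)\geq\delta(M).$$
\item[(D3)] If we extend $\M$ to be relaxed at a new place $q$, then $H^1(\Sigma,\M)$ is a subspace of $H^1(\Sigma\cup\{q\},\M)$ of codimension at most $\dim M$.
\end{enumerate}

Given $\sigma\in G_\Sigma$ and finitely many locally constant functions on $G_\Sigma$, the Chebotarev theorem provides infinitely many places $q\notin\Sigma$, with a choice of $G_q$, such that these functions take the same values at $\Frob_q$ as at $\sigma$. We will simply say that we choose $q$ with $\Frob_q=\sigma$; the functions are all of the cochains under consideration at the time.

\begin{lemma}\label{bc}
Let $F'/F$ be the extension cut out by a nonzero $\psi\in H^1(\Sigma,\F_p)$, and let $\kappa$ be the dimension of the kernel of $\cup\,\psi:H^1(\Sigma,\M)\to H^2(\Sigma,\M)$. Then
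$$h^1(\Sigma,\M|_{F'})\leq h^1(\Sigma,\M)+(p-1)\kappa,$$
and the kernel of $H^2(\Sigma,\M)\to H^2(\Sigma,\M|_{F'})$ has dimension at most $(p-1)h^1(\Sigma,\M)$.
\end{lemma}

\begin{proof}
Write $\F_p[\Gal(F'/F)]=\F_p[t]/t^p$ and $\M_i=\M\otimes\F_p[t]/t^i$. By Shapiro's lemma the cohomology of $\M|_{F'}$ is that of $\M_p$. For $i\geq2$ the map $\M_i\to\M$ has kernel $\M_{i-1}$ and factors through $\M_2$, whose connecting map is $\pm\cup\psi$. Hence $h^1(\Sigma,\M_i)\leq h^1(\Sigma,\M_{i-1})+\kappa$. Restriction is induced by $t^{p-1}:\M\to\M_p$, whose cokernel is $\M_{p-1}$, and this gives the second statement.
\end{proof}

From now on $S\supset P$ is a finite set of finite places, and $L/F$ is a finite Galois extension which contains $\mu_p$ and is unramified outside $S$ and $\infty$. Put $\Delta=\Gal(L/F)$, and let $H$ be the kernel of $G_\Sigma\to\Delta$, for the set $\Sigma\supset S$ in use. If $M$ is a $\Delta$-module, a cocycle $z\in Z^1(G_\Sigma,M)$ restricts to an equivariant homomorphism $H\to M$, which depends only on the class of $z$.

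\begin{lemma}\label{onto}
Let $M$ be a simple $\Delta$-module, and let $H'\subset H$ be an open normal subgroup of $G_\Sigma$ such that $G_\Sigma/H'$ has $s$ generators. Then $z(H')=M$ for every $z\in Z^1(G_\Sigma,M)$ outside a subspace of dimension at most $s\dim M$.
\end{lemma}

\begin{proof}
The image $z(H')$ is a submodule of $M$. If it is zero then $z$ is a cocycle of $G_\Sigma/H'$, and is determined by its values on generators.
\end{proof}

Replacing $H'$ by $H'\cap\ker z$ increases $s$ by at most $\dim M$. So the lemma can be applied repeatedly, to choose several cocycles which are jointly surjective on $H'$.

\begin{prop}\label{tower}
There are a tower $F=F_0\subset F_1\subset\cdots$ of cyclic extensions of degree $p$ and a constant $c$ with the following properties. The places of $S$ are inert in the tower, each step is ramified at a place outside $S$, and for every $j$ and every Selmer datum $\M$ over $F_j$ on a simple $\Delta$-module we have
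$$h^1(S,\M)\leq\max(\chi(\M),0)+c(j+1).$$
\end{prop}

\begin{proof}
By (D2) we need only consider data with $\chi(\M)\leq0$. Call a quantity bounded if it is bounded in terms of $\Delta$, $p$ and $|S|$; the number of data is bounded. We will construct $F_1/F$ so that $h^1(S,\M)$ increases by a bounded amount for all of these data at once. This suffices. Indeed, the ramification condition gives $\Gal(LF_1/F_1)=\Delta$, so we can iterate. The images in $\Delta$ of the decomposition groups at $S$ eventually stabilise, and from then on the set of data is constant and each step multiplies $\chi$ by $p$.

We first find a character $\psi_0$ which is inert at $S$. Choose nonzero unramified $\psi_v\in H^1(G_v,\F_p)$ for $v\in S$. The sum of the local pairings with the $\psi_v$ is a linear form on $H^1(S,\mu_p)$. As $[F(\mu_p):F]$ is prime to $p$, this form is evaluation at some element fixing $\mu_p$. Choose $q_0$ with this Frobenius, and put $\Sigma_0=S\cup\{q_0\}$. Some ramified $\psi_{q_0}\in H^1(G_{q_0},\F_p)$ then makes $(\psi_v)_{v\in\Sigma_0}$ orthogonal to $H^1(S,\mu_p)$. After changing its unramified part, the collection is orthogonal to $H^1(\Sigma_0,\mu_p)$, and so comes from some $\psi_0\in H^1(\Sigma_0,\F_p)$.

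Extend each $\M$ to be relaxed at $q_0$. Put $X_\M=H^1(\Sigma_0,\M)$ and $Y_\M=H^1(\Sigma_0,\M^*)$, so that $\dim Y_\M\geq\dim X_\M-\dim M$. Fix an isomorphism $\mu_p\cong\F_p$ over $L$. On $X_\M\times Y_\M$ we have the bilinear forms
$$\beta(x,y)=\langle x\cup\psi_0,y\rangle,\qquad \pi_{\sigma,\tau}(x,y)=\langle x(\sigma),y(\tau)\rangle-\langle x(\tau),y(\sigma)\rangle\quad(\sigma,\tau\in H).$$

We claim that there is a finite sum $\pi=\sum_i\pi_{\sigma_i,\tau_i}$ such that the left kernel of $\beta+\pi$ has bounded dimension for every $\M$. Given any $\pi$, call $\M$ large if this kernel has dimension greater than a constant $c_1$. The right kernel then has dimension greater than $c_1-\dim M$. The maps from $X_\M$ and $Y_\M$ to Galois cohomology have bounded kernels. So for a suitable bounded $c_1$, Lemma \ref{onto} lets us choose $2\dim M$ classes in the left kernel and $2\dim M$ classes in the right kernel, for every large $\M$, in such a way that all of the chosen classes are jointly surjective on $H$. There are therefore $\sigma,\tau\in H$ such that, for every large $\M$, evaluation at $(\sigma,\tau)$ maps the left kernel onto $M^2$ and the right kernel onto $(M^*)^2$.

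Now $\pi_{\sigma,\tau}$ is the pullback of a perfect pairing between $M^2$ and $(M^*)^2$. Pairing with the old right kernel shows that, for large $\M$, the left kernel of $\beta+\pi+\pi_{\sigma,\tau}$ consists of those $x$ in the old left kernel with $x(\sigma)=x(\tau)=0$. Its dimension has thus dropped. If $\M$ is not large, the new left kernel has dimension at most $c_1+2\dim M$. Repeating this proves the claim.

It remains to realise $\pi$ by a character. Let $\mathcal T=\bigoplus_\M X_\M\otimes Y_\M$, and view $\pi$ as a linear form on $\mathcal T$. Choose representing cocycles linearly, and for $t=\sum x\otimes y\in\mathcal T$ put $c_t=\sum x\cup y\in Z^2(G_{\Sigma_0},\mu_p)$. Let $\gamma=\prod_i[\sigma_i,\tau_i]$. All of the cocycles $x$ and $y$ vanish at $\gamma$. If $c_t=db$, then
$$b(\sigma\tau)=b(\sigma)+b(\tau)-c_t(\sigma,\tau)\qquad(\sigma,\tau\in H),$$
and so $b(\gamma)=-\pi(t)$. There are only finitely many such $b$. Choose $q$ with $\Frob_q=\gamma$, and put $\Sigma=\Sigma_0\cup\{q\}$.

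The $x$ and $y$ vanish on $G_q$, so $t\mapsto(c_t,0)$ defines a map $\mathcal T\to H^2_{\{q\}}(\Sigma,\mu_p)$. If $t$ is in the kernel, then $c_t=db$ on $G_\Sigma$ with $b|_{G_q}=0$. The restriction of $b$ to the kernel of $G_\Sigma\to G_{\Sigma_0}$ is an equivariant homomorphism which kills inertia at $q$, so $b$ factors through $G_{\Sigma_0}$. Hence $\pi(t)=-b(\Frob_q)=0$.

By (D1), $\pi$ is therefore given by pairing with an element of $H^1_{\Sigma_0}(\Sigma,\F_p)$. Its image $\psi'\in H^1(\Sigma,\F_p)$ is trivial on $G_v$ for $v\in\Sigma_0$. Each $c_t$ is locally trivial at $\Sigma_0$, so the pairing depends only on $\psi'$. Changing the sign of $\psi'$ if necessary, we get $\langle x\cup\psi',y\rangle=\pi(x,y)$.

Put $\psi=\psi_0+\psi'$. This is inert at $S$ and ramified at $q_0$, and $\langle x\cup\psi,y\rangle=(\beta+\pi)(x,y)$. By the claim and (D3), the kernel of $\cup\,\psi$ on $H^1(\Sigma,\M)$ is bounded, where $\M$ is relaxed at $q$. By Lemma \ref{bc} and (D3), the field $F_1$ cut out by $\psi$ is as required.
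\end{proof}

\section{Cup products}\label{cups}

Let $A$ be a nonzero $G_S$-module with an equivariant Lie bracket. We assume that $[A,A]=A$, and that $\delta(M)>0$ for every Jordan--H\"older factor $M$ of $A$. Put $T=S\setminus P$. We define $A^*\times A\to A^*$ by $(f\cdot x)(y)=f([x,y])$.

\begin{prop}\label{rank}
For every positive integer $C$ there is a finite tower $F'/F$ of cyclic extensions of degree $p$ with the following property. Over $F'$, let $r=h^1_P(S,A^*)$, and let $t$ be the number of places above $T$. Then for every nonzero $\xi\in H^1_P(S,A^*)$ the map
$$H^1(S,A)\to H^2_P(S,A^*),\qquad x\mapsto\xi\cup x$$
has rank at least $C(r+t+1)^2$.
\end{prop}

The proof occupies the rest of this section. Take $L=F(A,\mu_p)$, and work over the field $K=F_j$ of Proposition \ref{tower}, with $j$ large. Put $G=G_{K,S}$, and let $H$ be the kernel of $G\to\Delta$.

We call a quantity \emph{small} if it is bounded by a polynomial in $j$. The polynomial may depend on $F$, $S$, $A$, $C$ and the tower, but not on any later choices. A statement with small quantities in its hypotheses is asserted for all $j$ which are large enough in terms of the polynomials concerned. An open subgroup $H'\subset H$, normal in $G$, is \emph{allowable} if $G/H'$ has a small number of generators. The common kernel in $H$ of a small number of cocycles is allowable.

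\begin{lemma}\label{large}
\begin{enumerate}
\item If $M$ is $\F_p$ or a subquotient of $A$, then $h^2(S,M)=h^1_S(S,M^*)$ is small.
\item If $Y'\subset Z^1(G,A)$ has small codimension and $H'$ is allowable, then $y(H')=A$ for some $y\in Y'$.
\item Let $v\in P$, and let $u:A\to W$ be a nonzero $G_v$-map to a module of bounded dimension. Then the kernel of $u_*:Z^1(G,A)\to H^1(G_v,W)$ does not have small codimension.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume that $M$ is simple. The strict datum on $M^*$ has $\chi=-\delta(M)\leq0$, so Proposition \ref{tower} applies.

For (2), let $M$ be a simple quotient of $A$. By (1), the image of $Y'$ in $Z^1(G,M)$ has small codimension, and $\dim Z^1(G,M)\geq\delta(M)\geq p^j$. By Lemma \ref{onto}, the $y\in Y'$ for which $H'\to A\to M$ is zero form a subspace of codimension at least $p^j$ minus a small quantity. The number of simple quotients of $A$ is independent of $j$, so these subspaces do not cover $Y'$. For $y$ outside their union, the submodule $y(H')$ is all of $A$.

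For (3), take a composition series $(A_i)$ of $A$, with $i$ minimal such that $u(A_i)\neq0$. Put $M=A_i/A_{i-1}$, and let $M_v\neq M$ be the kernel of $M\to W$. Let $\M$ be the datum with this condition at $v$ and relaxed elsewhere. The cokernel of $H^1(S,A_i)\to H^1(S,M)$ is small by (1), and the kernel of $H^1(G_v,M/M_v)\to H^1(G_v,W)$ is bounded. So up to a small error, the rank of $u_*$ is at least
$$h^1(S,M)-h^1(S,\M)\geq\delta(M)-\max(\chi(\M),0),$$
by Proposition \ref{tower}. The right hand side is $\min(\delta(M),[K_v:\Q_p]\dim M/M_v)$, which is at least $p^j$.
\end{proof}

Put $\Xi=H^1_P(S,A^*)$ and $r=\dim\Xi$. By Lemma \ref{large}(1), $r$ is small. For a finite set $Q$ of places outside $S$ which split completely in $LK$, let $Y_Q\subset Z^1(G,A)$ be the space of cocycles which vanish identically on $G_v$ for all $v\in T\cup Q$. This has small codimension if $|Q|$ is small. We say that $Q$ is \emph{good} if
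\begin{enumerate}
\item[(a)] evaluation at the Frobenius elements maps $Y_\emptyset$ onto $A^Q$, and
\item[(b)] every class in $H^1(S,\mu_p)$ which is locally trivial at $S$ is locally trivial at $Q$.
\end{enumerate}

\begin{lemma}\label{good}
If $Q$ is good and $\Sigma=S\cup Q$, then $H^1_P(\Sigma,A^*)=\Xi$, and restriction to inertia maps $H^1(\Sigma,\F_p)$ onto $\F_p^Q$.
\end{lemma}

\begin{proof}
Apply global reciprocity to $\xi\in H^1_P(\Sigma,A^*)$ and $y\in Y_\emptyset$. The local terms at $S$ vanish. By (a), $\xi$ is then orthogonal to every unramified class at each $q\in Q$, so it is unramified at $Q$. The second statement is Poitou--Tate dual to (b).
\end{proof}

We now treat two products at the same time. Let $N$ be either $\F_p$ or $A$, and let $\{\ ,\ \}:N\times A\to A$ be scalar multiplication or the Lie bracket respectively. For $f\in A^*$, $x\in N$ and $y\in A$, the expression $f(\{x,y\})$ defines elements $f\cdot x\in A^*$ and $f\cdot y\in N^*$. Since $\{N,A\}$ spans $A$, the resulting map
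$$\iota:A^*\to\Hom(A,N^*)$$
is injective.

Let $\Sigma=S\cup Q$. An element $y\in Y_Q$ defines a class in $H^1_{T\cup Q}(\Sigma,A)$, with zero local components. For $\xi\in\Xi$ and $x\in H^1(\Sigma,N)$ put
$$(\xi,x,y)=\langle\xi\cup x,y\rangle=\pm\langle\xi\cup y,x\rangle.$$
Here $\xi\cup x\in H^2_P(\Sigma,A^*)$. If $\xi$ is represented by $(\xi,(e_v)_{v\in P})$, then $\xi\cup y\in H^2_\Sigma(\Sigma,N^*)$ has local components $e_v\cup y$ at $P$, and zero at $T\cup Q$. By (D1), the value $(\xi,x,y)$ is unchanged on enlarging $Q$, as long as $y$ remains in $Y_Q$.

\begin{lemma}\label{key}
Let $Q$ be a small good set, let $y_1,\dots,y_s$ be a small number of elements of $Y_Q$, and let $Y'\subset Y_Q$ have small codimension. Let $\xi\in\Xi$ be nonzero. Then there is a place $q$ such that $Q'=Q\cup\{q\}$ is good and $y_1,\dots,y_s\in Y_{Q'}$, and there are $x\in H^1(S\cup Q',N)$ and $y\in Y'\cap Y_{Q'}$ with $(\xi,x,y)\neq0$.
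\end{lemma}

\begin{proof}
Let $H_1\subset H$ be the common kernel of $\xi$, of the $y_i$, and of all classes in $H^1(S,N^*)$ and $H^1(S,\mu_p)$ which are locally trivial at $S$. It is allowable by Lemma \ref{large}(1). Put $a=\dim A$. By Lemma \ref{large}(2) there are $z_1,\dots,z_a\in Y_Q$ which jointly map $H_1$ onto $A^a$. Choose $\sigma_0\in H_1$ such that the $z_i(\sigma_0)$ form a basis of $A$, and let $H_2\subset H_1$ be the common kernel of the $z_i$. If $\Frob_q\in\sigma_0H_2$, then $Q'$ is good and the $y_i$ lie in $Y_{Q'}$.

Let $Y_1=\{y\in Y':y(\sigma_0)=0\}$, and put $\Sigma=S\cup Q$. If $\xi\cup y\neq0$ in $H^2_\Sigma(\Sigma,N^*)$ for some $y\in Y_1$, we take $\Frob_q=\sigma_0$ and obtain $x$ from (D1). So assume that all of these classes vanish. We can then choose $b_y\in C^1(G_\Sigma,N^*)$, linearly in $y\in Y_1$, such that
\begin{equation}\label{beq}
db_y=\xi\cup y,\qquad b_y|_{G_v}-e_v\cup y\text{ is a coboundary for all }v\in\Sigma,
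\end{equation}
where $e_v=0$ for $v\notin P$. In particular $b_y$ vanishes on $G_v$ for $v\in Q$. As in the proof of Proposition \ref{tower}, it follows that $b_y$ factors through $G$. The first equation says that
\begin{equation}\label{mult}
b_y(gh)=b_y(g)+gb_y(h)-\xi(g)\cdot gy(h),
\end{equation}
so $b_y$ is a homomorphism on $H_1$. Let $Y_2=\{y\in Y_1:b_y(\sigma_0)=0\}$.

Suppose that there are $y\in Y_2$ and $\tau\in H_2$ with $y(\tau)=0$ and $b_y(\tau)\neq0$. Take $\Frob_q=\sigma_0\tau$, so that $y\in Y_{Q'}$ and $b_y(\Frob_q)\neq0$. If $\xi\cup y$ vanished in $H^2_{S\cup Q'}(S\cup Q',N^*)$, there would be a solution $b'$ of \eqref{beq} on $G$ with $b'(\Frob_q)=0$. But $b'-b_y$ would be a cocycle which is locally trivial at $S$, so it would vanish on $H_1$, a contradiction. Thus (D1) again provides $x$.

It remains to rule out the possibility that $b_y$ vanishes on $H_2\cap\ker y$ for every $y\in Y_2$. Assume that it does. We first show that there is a single $u\in\Hom(A,N^*)$ with
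\begin{equation}\label{ueq}
b_y=u\circ y\text{ on }H_2\qquad\text{for all }y\in Y_2.
\end{equation}
Call $y$ full if $y(H_2)=A$. A full $y$ satisfies \eqref{ueq} for a unique map $u=u_y$. If $(y,y')$ maps $H_2$ onto $A^2$, then $u_{y+y'}(\alpha+\alpha')=u_y(\alpha)+u_{y'}(\alpha')$ for all $\alpha,\alpha'\in A$, so $u_y=u_{y'}$. Given any two elements of $Y_2$, Lemma \ref{large}(2) provides a $y'\in Y_2$ which maps their common kernel in $H_2$ onto $A$. This shows that $u_y$ is the same for all full $y$. It also shows that every $y$ is a difference $(y+y')-y'$ of full elements, which proves \eqref{ueq}.

For $g\in G$ and $\tau\in H_2$, equation \eqref{mult} gives
$$b_y(g\tau g^{-1})=gb_y(\tau)-\xi(g)\cdot gy(\tau),\qquad y(g\tau g^{-1})=gy(\tau).$$
Taking $y$ full, we find that $gu-u=\iota\xi(g)$; that is, $du=\iota\xi$. So $b_y-u\cup y$ is a cocycle which vanishes on $H_2$. Such cocycles form a space of small dimension. Hence $b_y=u\cup y$ for all $y$ in a subspace $Y_3\subset Y_2$ of small codimension.

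Let $v\in P$. The map $u_v=u-\iota e_v$ is $G_v$-equivariant, since $de_v=\xi|_{G_v}$. By \eqref{beq}, $u_v\circ y$ is a coboundary on $G_v$ for all $y\in Y_3$. Lemma \ref{large}(3) now shows that $u_v=0$. Thus $(\iota\xi,(\iota e_v))$ is the differential of $u$, and $\xi$ maps to zero in $H^1_P(S,\Hom(A,N^*))$. But $H^0_P$ vanishes on every module, so $H^1_P$ is left exact. As $\iota$ is injective, we conclude that $\xi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank}]
If $r=0$ we take $F'=K$. Otherwise put $m=C(r+p|T|+1)^2+pr$, which is small. We claim that there is a nonempty good set $Q$ such that, with $\Sigma=S\cup Q$, the map
\begin{equation}\label{mxi}
H^1(\Sigma,N)\to H^2_P(\Sigma,A^*),\qquad x\mapsto\xi\cup x
\end{equation}
has rank at least $m$, for both choices of $N$ and every nonzero $\xi\in\Xi$.

Start with $Q=\emptyset$, and apply Lemma \ref{key} repeatedly, first with $N=\F_p$ and then with $N=A$. This produces pairs $(x_i,y_i)$. At each step we require all of the earlier $y_i$ to remain in $Y_Q$. We take $Y'$ to be the space of $y\in Y_Q$ with $(\xi,x_i,y)=0$ for all earlier $i$ and all $\xi\in\Xi$. Write $\ell_i$ for the linear form $\xi\mapsto(\xi,x_i,y_i)$.

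The steps are grouped into rounds. Within a round, we apply the lemma to a nonzero $\xi$ killed by all of the $\ell_i$ found so far in that round. The round ends when there is no such $\xi$, which happens after at most $r$ steps. We perform $m$ rounds for each $N$. There are at most $2mr$ steps in all. So $|Q|\leq2mr$, and the codimension of $Y'$ in $Y_Q$ is at most $2mr^2$, at every step. These bounds are small, and the construction succeeds once $j$ is large.

For fixed $N$ and $\xi\neq0$, the matrix $((\xi,x_i,y_{i'}))_{i,i'}$ is triangular, and it has a nonzero diagonal entry in each round. This proves the claim.

We next choose $\psi\in H^1(\Sigma,\F_p)$ which is ramified at every $q\in Q$, and has $\xi\cup\psi\neq0$ for all nonzero $\xi\in\Xi$. By Lemma \ref{good}, the restrictions to inertia at $Q$ extend to a system of coordinates on $H^1(\Sigma,\F_p)$. In these coordinates, the characters ramified at all of $Q$ form a product of sets of size at least $p-1\geq2$. On a subspace of codimension at least $m$, some $m$ of the coordinates are determined by the others. Such a subspace therefore contains a proportion at most $2^{-m}$ of these characters. Since $2^m>p^r$, a suitable $\psi$ exists. Let $F'/K$ be the extension which it cuts out.

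By Lemmas \ref{bc} and \ref{good}, $h^1_P(\Sigma,A^*|_{F'})\leq r$. Restriction is injective on $H^1_P$, by left exactness, so
$$\Xi=H^1_P(S,A^*|_{F'}).$$
Let $x\in H^1(\Sigma,A)$ and $q\in Q$. The restriction of $x$ to inertia at $q$ is a homomorphism, which factors through the unique quotient of order $p$. Since $F'/K$ is ramified at $q$, the class $x|_{F'}$ is unramified above $q$. Thus $x|_{F'}\in H^1(S,A|_{F'})$.

Finally, restriction commutes with cup products. By Lemma \ref{bc}, its kernel on $H^2_P(\Sigma,A^*)$ has dimension at most $(p-1)r$. Using \eqref{mxi} with $N=A$, we see that the map in the proposition has rank at least $m-(p-1)r$. As $t\leq p|T|$, this is enough.
\end{proof}

Each step of the tower $F'/F$ is ramified at a place supplied by the Chebotarev theorem, and such a place can be chosen to avoid any finite set. So $F'$ can be taken linearly disjoint from any given finite extension of $F$.

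\section{Irreducible components}

We can now prove the theorem of the introduction, in a slightly more precise form. Keep the notation $\cO$, $\varpi$, $k$, $\rhobar$, $\mu$ used there. For a finite extension $F'/F$, let $R$ be the universal ring for lifts of $\rhobar|_{G_{F',S}}$ with determinant $\mu$. For a place $v$ of $F'$ above $T=S\setminus P$, let $R_v$ be the corresponding local lifting ring, and let $R_T$ be the completed tensor product of the $R_v$ over $\cO$.

\begin{thm}\label{main}
Let $p>2$ and $n\geq2$. If $F$ is totally real, suppose that no Jordan--H\"older factor of $\ad^0\rhobar$ is totally even. Fix an integer $c\geq3$. Then there is a finite tower $F'/F$ of cyclic extensions of degree $p$, linearly disjoint from any prescribed finite extension, such that:
\begin{enumerate}
\item $R$ is a complete intersection, flat over $\cO$, of relative dimension $n^2-1+\delta$, where
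$$\delta=(n^2-1)[F':\Q]-\sum_{v|\infty}\dim_kH^0(G_{F'_v},\ad^0\rhobar).$$
\item Taking preimages under $\Spec R\to\Spec R_T$ is a bijection from the irreducible components of $\Spec R_T$ to those of $\Spec R$.
\item If $H^2(G_{F_v},\ad^0\rhobar)=0$ for all $v\in T$, then $R$ and $R/\varpi$ are unique factorisation domains, and are regular in codimension $c$.
\end{enumerate}
\end{thm}

\begin{proof}
The Lie algebra $A=\ad^0\rhobar=\mathfrak{sl}_n(k)$ is perfect, because $p>2$. Let $F'$ be given by Proposition \ref{rank}, with $C$ sufficiently large in terms of $c$, $n$ and $k$. We work over $F'$ from now on, and write $t=|T|$.

Let $\widetilde R$ classify lifts $\rho$ of $\rhobar$ with determinant $\mu$, together with elements $\alpha_v\in\SL_n$, for $v\in T$, which lift the identity. This is a power series ring in $t(n^2-1)$ variables over $R$. We make it an $R_T$-algebra by means of the lifts $\alpha_v^{-1}\rho|_{G_v}\alpha_v$. Its relative tangent space is the space $Z^1_T$ of $1$-cocycles of the complex computing $H^*_T(S,A)$.

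We recall the obstruction theory of $\widetilde R$ (cf.\ \cite[\S2.2]{CHT}). Take a small extension of $R_T$-algebras, with kernel $I$, and let $\rho_v$ be the given local lifts. Choose lifts $\widetilde\alpha_v$ of the $\alpha_v$, and a continuous set-theoretic lift $\widetilde\rho$ of $\rho$ with determinant $\mu$. The cochains
$$\widetilde\rho(g)\widetilde\rho(h)\widetilde\rho(gh)^{-1}-1,\qquad \widetilde\alpha_v^{-1}\widetilde\rho(g)\widetilde\alpha_v\rho_v(g)^{-1}-1$$
define a class in $H^2_T(S,A)\otimes_kI$, which is the obstruction to lifting.

Put $d=\dim_kZ^1_T$ and $e=\dim_kH^2_T(S,A)$, and write $\widetilde R=R_T[[X_1,\dots,X_d]]/J$. Let $\mathfrak m$ be the maximal ideal of the power series ring. The obstruction to lifting the universal object modulo $\mathfrak mJ$ has $e$ components in $J/\mathfrak mJ$, and by universality they span this space. Lifting them, we obtain
$$\widetilde R=R_T[[X_1,\dots,X_d]]/(f_1,\dots,f_e).$$
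The images of the $f_i$ in $k[[X_1,\dots,X_d]]$ have no terms of degree less than two. Let $q_i$ be their quadratic terms. By (D1), $H^3_T(S,A)=0$, and the dual of $H^2_T(S,A)$ is $\Xi=H^1_P(S,A^*)$. The Euler characteristic formulas give $d-e=n^2-1+\delta$.

The nontrivial $k$-linear combinations of the $q_i$ are quadratic forms $q_\xi$ on $Z^1_T$, indexed by the nonzero $\xi\in\Xi$. By functoriality of obstructions, $q_\xi(x)$ is the pairing of $\xi$ with the obstruction to lifting the tangent vector $x$ from $k[\epsilon]/\epsilon^2$ to $k[\epsilon]/\epsilon^3$. We compute this on the subspace $Y\subset Z^1_T$ of cocycles $x$ which vanish on $G_v$ for all $v\in T$, taken with zero local components. We may use
$$\widetilde\rho=(1+\epsilon x+\epsilon^2x^2/2)\rhobar,\qquad\widetilde\alpha_v=1.$$
The obstruction is then represented by $(g,h)\mapsto\frac12[x(g),gx(h)]$, with zero local components. So, identifying $k$-bilinear and $\F_p$-bilinear forms by the trace, the polar form of $q_\xi$ on $Y$ is $\pm\langle\xi\cup x,y\rangle$.

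For $v\nmid p$ we have $\dim Z^1(G_v,A)\leq3\dim A$. Hence the cokernels of $Y\to H^1(S,A)$ and $Y\to H^1_T(S,A)$ have dimension at most $3t\dim A$ and $4t\dim A$ respectively. By Proposition \ref{rank} and (D1), the rank of $q_\xi$ over $k$ is therefore at least
$$\frac{C(e+t+1)^2-7t\dim A}{[k:\F_p]}\geq e(2e+c),$$
by our choice of $C$. So Lemma \ref{quadrics} below applies to the $f_i$, over $R_T$ and over each of its quotients.

By Lemma \ref{local} below, $R_T$ is a complete intersection, flat over $\cO$ of relative dimension $t(n^2-1)$. Lemma \ref{quadrics}(1) shows that $\widetilde R$ is flat over $R_T$, and is a complete intersection of relative dimension $t(n^2-1)+d-e$ over $\cO$. This proves (1).

If $\mathfrak p$ is a minimal prime of $R_T$, then $\mathfrak p\widetilde R$ is prime by Lemma \ref{quadrics}(2). By faithful flatness these primes are distinct, and they are exactly the minimal primes of $\widetilde R$. The minimal primes of $\widetilde R$ are also the extensions of those of $R$. Setting all $\alpha_v=1$ gives (2).

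The hypothesis of (3) says that $H^0(G_v,A^*)=0$ for $v\in T$. This persists in a cyclic extension of degree $p$, so $R_T$ is formally smooth over $\cO$. By Lemma \ref{quadrics}(3), $\widetilde R$ and $\widetilde R/\varpi$ are regular in codimension $c$, and hence so are $R$ and $R/\varpi$. A local complete intersection which is regular in codimension $3$ is a unique factorisation domain, by \cite[XI, Corollaire 3.14]{SGA2}.
\end{proof}

In particular, over $F'$ the representation $\rhobar$ has a lift to characteristic zero which is unramified outside $S$ and has determinant $\mu$. We also obtain the promised connectedness statement.

\begin{cor}\label{family}
Let $p>2$ and $n\geq 2$, and let $F$ be any number field. Let $\rho_1,\rho_2:G_F\to\GL_n(\cO)$ be continuous and unramified almost everywhere. Suppose that
\begin{enumerate}
\item the inertia groups at the places prime to $p$ have finite images, and
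\item $\det\rho_1$ and $\det\rho_2$ agree on an open subgroup.
\end{enumerate}
Then there is a finite extension $F'/F$ such that $\rho_1|_{G_{F'}}$ and $\rho_2|_{G_{F'}}$ are points of the same lifting ring $R$ of $G_{F',P}$, and $R$ is a unique factorisation domain. Moreover, $H^2(G_{F',P},\ad^0\rho_x)=0$ for all closed points $x$ of a dense open subset of $\Spec R[1/p]$.
\end{cor}

\begin{proof}
After a finite extension, $F$ is totally imaginary, and the $\rho_i$ are residually trivial, are unramified outside $p$, and have the same determinant. Apply Theorem \ref{main} with $S=P$. The tangent space of $\Spec R[1/p]$ at a closed point $x$ is $Z^1(G_{F',P},\ad^0\rho_x)$, whose dimension is $n^2-1+\delta+\dim H^2(G_{F',P},\ad^0\rho_x)$. So the last term vanishes on the regular locus.
\end{proof}

\begin{lemma}\label{quadrics}
Let $c\geq1$, and let $q_1,\dots,q_e\in k[X]=k[X_1,\dots,X_d]$ be quadratic forms, every nontrivial $k$-linear combination of which has rank at least $e(2e+c)$. Let $B$ be a complete Noetherian local ring with residue field $k$. Let $f_1,\dots,f_e\in B[[X]]$ reduce to power series $\bar f_i\in k[[X]]$ with leading forms $q_i$, and put $B'=B[[X]]/(f_1,\dots,f_e)$. Then:
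\begin{enumerate}
\item the $f_i$ are a regular sequence, and $B'$ is flat over $B$;
\item if $B$ is a domain, so is $B'$;
\item if $B$ is regular, then $B'$ is regular in codimension $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $e\geq1$. Let $q$ be a nontrivial $\bar k$-linear combination of the $q_i$. The $\bar k$-span of its Galois conjugates is defined over $k$, and is spanned by at most $e$ of these conjugates. Some nontrivial $k$-linear combination therefore has rank at most $e$ times that of $q$. So $q$ has rank at least $2e+c$.

Let $W\subset\mathbb A^d$ be the locus where the Jacobian matrix of the $q_i$ has rank less than $e$. It is the union of the radicals of the forms $q$, which are parametrised by $\mathbb P^{e-1}$. Hence
$$\dim W\leq d-(2e+c)+(e-1)=d-e-c-1.$$
Every component of the common zero locus of the $q_i$ has dimension at least $d-e$, so it meets the complement of $W$. Thus $k[X]/(q_i)$ is a complete intersection of dimension $d-e$, smooth in codimension $c$. It is geometrically normal and graded, so it is geometrically integral. It follows that, for every field extension $k'/k$, the $\bar f_i$ are a regular sequence in $k'[[X]]$, and that the quotient has associated graded ring $k'[X]/(q_i)$. In particular this quotient is a domain. The local criterion for flatness now gives (1).

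For (2) we may assume that $B$ is not a field. Choose a local injection of $B$ into a complete discrete valuation ring $V$, and put $V'=V[[X]]/(f_i)$. As in (1), $V'$ is flat over $V$. Its special fibre is a domain, so $V'$ is a domain. Choose monomials $(X^\alpha)_{\alpha\in I}$ which form a basis of $k[X]/(q_i)$. By completeness and flatness, the map $(b_\alpha)\mapsto\sum b_\alpha X^\alpha$ gives isomorphisms $B^I\cong B'$ and $V^I\cong V'$. So $B'$ embeds in $V'$.

For (3), let $\mathfrak a\subset B'$ be the ideal of $e\times e$ minors of $(\partial f_i/\partial X_l)$. The ring $B'$ is regular away from $V(\mathfrak a)$. Modulo the maximal ideal of $B$, the terms of degree $e$ of these minors define $W$. Hence
$$\dim B'/\mathfrak a\leq\dim B+\dim W\leq\dim B'-c-1.$$
Since $B'$ is Cohen--Macaulay, no prime of height at most $c$ contains $\mathfrak a$.
\end{proof}

\begin{lemma}\label{local}
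If $v\nmid p$, then $R_v$ is a complete intersection, flat over $\cO$ of relative dimension $n^2-1$.
\end{lemma}

\begin{proof}
By the local Euler characteristic formula, $R_v$ has a presentation over $\cO$ with $n^2-1$ more variables than relations. It is therefore enough to show that $\dim R_v/\varpi\leq n^2-1$. Let $R_v^\square$ be the lifting ring with no condition on the determinant. By \cite[Theorem 2.5]{Sh}, it is flat over $\cO$ of relative dimension $n^2$. Twisting by the unramified character $\Frob_v\mapsto1+z$ defines a map $R_v^\square/\varpi\to(R_v/\varpi)[[z]]$. Its closed fibre is a quotient of $k[[z]]/((1+z)^n-1)$, so the map is finite, and the bound follows.
\end{proof}

\end{document}
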